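\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\bD}{\bar\Delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
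\DeclareMathOperator{\avg}{avg}

\begin{document}
\title[Einstein limits are orbifolds to infinite order]{Non-collapsed limits of Einstein manifolds are orbifolds to infinite order at almost every singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-collapsed Gromov--Hausdorff limit of Einstein $n$-manifolds is conjectured to be an orbifold away from a set of codimension five. We prove in every dimension that it is an orbifold to infinite order at $\cH^{n-4}$-almost every singular point. For each $N$, the $\rho$-ball at such a point is $\rho^N$-close to a ball in a smooth orbifold, and the closeness holds in $C^N$ outside the $\rho^N$-neighborhood of the orbifold locus. In particular, the singular set is rectifiable of every order.
\end{abstract}
\maketitle

\section{Introduction}
The way Einstein metrics degenerate is recorded by the singularities of their limits. Throughout the paper, $(X,d)$ is a pointed Gromov--Hausdorff limit of complete $n$-manifolds $(M_i,g_i,p_i)$ with
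\begin{equation}\label{eq-setting}
\Ric_{g_i}=\lambda_ig_i,\qquad |\lambda_i|\le n-1,\qquad \Vol B_1(p_i)\ge v>0 .
\end{equation}
Its regular set $R_X$ is a smooth manifold with $\Ric_g=\lambda g$ \cite{A90,CC97}. If $n=4$, then $X$ is an orbifold \cite{A89,BKN,T90,CN}, so we assume $n\ge5$. Cheeger--Naber \cite{CN} proved that the singular set $S_X$ has codimension at least four. Jiang--Naber \cite{JN} proved that it is rectifiable, and that at $\cH^{n-4}$-a.e.\ $x\in S_X$ the only tangent cone is
$$C_\Gamma=\R^{n-4}\times\R^4/\Gamma ,$$
where $\Gamma=\Gamma_x\subset O(4)$ is a finite group acting freely on $S^3$. We write $\Sigma=\R^{n-4}\times\{0\}$.

Recently Si--Xu \cite{SX} studied these singularities through the orthonormal frame bundle. The fiber over $x$ is the quotient of $O(n)$ by an infinitesimal holonomy group, and they observe that the frame bundle resolves the cone $\R^4/\mathbb Z_2$. It resolves every orbifold singularity in the same way. Thus one is led to ask how much of $X$ is an orbifold.

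The \emph{codimension five conjecture}, formulated by Huang--Ozuch \cite{HO}, predicts that $X$ is a smooth orbifold outside a set of dimension at most $n-5$. For polarized K\"ahler--Einstein sequences this question is accessible by algebraic methods \cite{DS,LT}. For $n=5$, Huang--Ozuch proved orbifold regularity outside countably many points and countably many nowhere dense subsets of Lipschitz curves. Their theorem allows these subsets to have positive length. In general the difficulty is that Ricci-flat bubbles may accumulate at $x$ and resolve the nearby singularities. We know of no earlier published result that gives a rate of convergence to $C_\Gamma$ at almost every singular point.

Our main result is that, at almost every singular point, the bubbles are smaller than every power of the distance and the metric has a Taylor expansion of every order.

\begin{theorem}\label{thm-main}
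Let $X$ be a limit of manifolds satisfying \eqref{eq-setting}. For $\cH^{n-4}$-a.e.\ $x\in S_X$ and every $N\in\mathbb N$ there are a smooth $\Gamma_x$-invariant metric $g_0$ near $0\in\R^n$, with $\Ric_{g_0}-\lambda g_0$ vanishing to order $N$ at $0$, and a Lipschitz map $\pi$ from a neighborhood of $x$ to the orbifold $O=(\R^n/\Gamma_x,g_0)$, such that $\pi(x)=0$ and the following hold for all small $\rho$.
\begin{enumerate}[\rm(1)]
\item $|d_O(\pi(p),\pi(q))-d(p,q)|\le\rho^N$ for all $p,q\in B_\rho(x)$.
\item Let $O_\rho$ be the set of points of $B_\rho(0)\subset O$ at distance $>\rho^N$ from $\Sigma$. Then $\pi^{-1}(O_\rho)\subset R_X$ is mapped diffeomorphically onto $O_\rho$, and
$$\|\pi_*g-g_0\|_{C^N(O_\rho)}\le\rho^N.$$
\item $|\Vol B_\rho(x)-\Vol B_\rho(0)|\le\rho^N$.
\end{enumerate}
\end{theorem}

A single orbifold serves for many points at once. This upgrades the Lipschitz rectifiability of \cite{JN} to rectifiability of every order.

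\begin{theorem}\label{thm-rect}
For every $N\ge2$, the set $S_X$ is covered, up to an $\cH^{n-4}$-null set, by countably many compact sets $Z$ with the following property. There are a group $\Gamma$, a $\Gamma$-invariant $C^N$ metric $g_*$ on an open subset of $\R^n$, and a Lipschitz map $\pi$ from a neighborhood of $Z$ to $(\R^n/\Gamma,g_*)$ with $\pi(Z)\subset\Sigma$, such that {\rm(1)--(3)} hold for the balls about $x$ and $\pi(x)$, uniformly in $x\in Z$. In particular, for all sufficiently close $x,x'\in Z$,
$$|d(x,x')-d_{(\Sigma,g_*)}(\pi(x),\pi(x'))|\le d(x,x')^N .$$
\end{theorem}

For an open set $\Omega\subset R_X$, define the infinitesimal holonomy group of $\Omega$ at $x$, in the spirit of \cite{SX}, by taking limits of holonomies of loops in $\Omega$ that shrink to $x$ with length tending to zero.

\begin{theorem}\label{thm-frame}
For $\cH^{n-4}$-a.e.\ $x\in S_X$ and every $N\ge1$ there is an open set $\Omega\subset R_X$, with $\Vol(B_\rho(x)\setminus\Omega)\le\rho^N$ for small $\rho$, on which $\Rm,\dots,\nabla^N\Rm$ are bounded. The canonical metric on the frame bundle of $\Omega$ has bounded curvature, and the infinitesimal holonomy group of $\Omega$ at $x$ is $\Gamma_x$.
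\end{theorem}

\begin{remark}~
\begin{enumerate}
\item Nothing is assumed about holonomy, stability or integrability of the bubbles. No classification of Ricci-flat ALE spaces is used.
\item We do not prove the codimension five conjecture. Theorem \ref{thm-main} shows that the non-orbifold set can have positive $\cH^{n-4}$-measure only if the size of the bubbles vanishes to infinite order without vanishing identically. Example \ref{ex-ucp} shows why our identities alone do not exclude this.
\item One should expect an exceptional set even among points with tangent cone $C_\Gamma$. There are Calabi--Yau metrics with an isolated singularity whose tangent cone is $\mathbb C\times\mathbb C^2/\mathbb Z_2$ \cite{Sz}.
\item The closest result known to us in another setting is the $C^\infty$-rectifiability of stationary integral varifolds, due to Brena--De Lellis--Franceschini \cite{BDF}.
\end{enumerate}
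\end{remark}

We now describe the proof. The cone $C_\Gamma$ carries $n-4$ functions with Hessian $0$ and one with Hessian $g$. Our basic tool is an exact identity for their counterparts on $X$, in which all terms linear in the errors cancel (Lemma \ref{lem-identity}). We use it twice.

First, it shows that the volume ratio differs from $1/|\Gamma|$ only to second order. This is an analogue of Simon's density estimate at cylindrical minimal cones \cite{Si}, and it gives a small polynomial rate of convergence almost everywhere. From this rate we build harmonic coordinates outside a tube of variable radius $s$ which contains all the bubbles. The tube is in the spirit of the neck regions of \cite{JN}.

Second, suppose that the metric has a Taylor expansion of order $k$. We subtract the identity for the Taylor polynomial from the identity for $X$. What remains is a linear system for the energy of the bubbles, and this system has a monotone quantity of the type introduced by Weiss \cite{W}. Averaging that quantity over nearby singular points shows that the bubbles have energy of order higher than $k$. This in turn improves the order of the expansion. The use of a Poisson equation to measure a bubble comes from Biquard--Hein \cite{BH}.

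Section \ref{sct-2} collects preliminaries. Section \ref{sct-3} proves the identity and the first rate. Section \ref{sct-4} constructs the coordinates, and Section \ref{sct-5} estimates the energy of the bubbles. The theorems are proved in Section \ref{sct-6}, and Section \ref{sct-7} contains two examples.

\section{Preliminaries}\label{sct-2}
Put $m=n-4$. Points of $\R^n$ are written $(y,z)\in\R^m\times\R^4$, and $r=|z|$. The indices $a,b$ refer to $y$, the indices $i,j,l$ on tensors refer to $z$, and $\mu,\nu$ refer to both. Repeated indices are summed. The Euclidean Laplacian is $\bD$, and $\avg$ denotes a mean value. Tensors on $\R^n$ are taken to be $\Gamma$-invariant. Since $\Gamma$ fixes no nonzero vector in $\R^4$, an invariant vector field has $z$-component $O(r)$, and an invariant affine function depends only on $y$. We write $A\lesssim B$ for $A\le CB$, where $C$ does not depend on the scale under consideration.

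\subsection{Limits of Einstein manifolds}
We use the following facts.
\begin{enumerate}[(L1)]
\item The class of limits of \eqref{eq-setting} is closed under blow-up and under non-collapsed convergence. Along such a convergence volumes converge, and the convergence is smooth on compact subsets of the regular set of the limit. The singular set has codimension at least four \cite{A90,Co,CC97,CN}.
\item $S_X$ has locally finite $\cH^m$-measure. Up to a null set, it is a countable union of bi-Lipschitz images of subsets of $\R^m$, and each of its points has a unique tangent cone, of the form $C_\Gamma$ \cite{JN}.
\item Volume and Laplacian comparison, the Poincar\'e, Sobolev and segment inequalities, the gradient estimate, and cut-off functions with bounded Laplacian are available on $X$ \cite{CC96,CC00,CJN}. A solution of $\Delta f=\mathrm{const}$ is locally Lipschitz and has $\nabla^2f\in L^2_{\rm loc}$. Since $S_X$ has zero capacity, Bochner's identity for such functions holds weakly across $S_X$.
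\end{enumerate}

We call $X$ \emph{$\delta$-conical at $(x,t)$} if $t\le\delta$ and $B_{1/\delta}(x)\subset t^{-1}X$ is $\delta$-close to the ball about the origin of $C_\Gamma$. By (L1), for small $\delta$ the closeness is smooth away from a small neighborhood of $\Sigma$.

A \emph{system} is a map $f=(f_0,\dots,f_m)$ with $\Delta f_0=n$ and $\Delta f_a=0$. The \emph{model system} on $C_\Gamma$ is $(\frac12(|y|^2+r^2),y)$. The errors of a system are
\begin{gather*}
A_0=\nabla^2f_0-g,\qquad A_a=\nabla^2f_a,\\
P_{ab}=\la\nabla f_a,\nabla f_b\ra-\delta_{ab},\quad P_{a0}=P_{0a}=\la\nabla f_a,\nabla f_0\ra-f_a,\quad P_{00}=|\nabla f_0|^2-2f_0 .
\end{gather*}
For $I,J\in\{0,\dots,m\}$ they satisfy
\begin{equation}\label{eq-P}
dP_{IJ}=A_I(\nabla f_J)+A_J(\nabla f_I),\qquad \tfrac12\Delta P_{IJ}=\la A_I,A_J\ra+\lambda\la\nabla f_I,\nabla f_J\ra .
\end{equation}

\subsection{Almost affine coordinates}
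A \emph{shell} is a set $\{|y|<c_1,\ c_2<r<c_3\}\subset\R^n$ with $c_2>0$. It is simply connected.

\begin{lemma}\label{lem-affine}
Let $\Omega\Subset\Omega'$ be shells. Let $g$ be an invariant metric on $\Omega'$ with $\Ric=\lambda g$, and let $f$ be an invariant system. Suppose that they are sufficiently close in $C^{10}$ to the Euclidean metric and to the model system. Put $\beta=\|A\|_{L^2(\Omega')}+|\lambda|$. Then $\Omega$ has equivariant coordinates, $C^1$-close to $(y,z)$, whose $g$-Hessians are $O(\beta)$ in $C^3$.
\end{lemma}
\begin{proof}
Each $A_I$ lies in the kernel of the Lichnerowicz Laplacian, so its derivatives are $O(\beta)$ on compact subsets. Up to sign, the antisymmetrized derivative of $A_I$ is $\Rm(\cdot,\cdot,\nabla f_I,\cdot)$. Hence every component of $\Rm$ with an entry in the span of the $\nabla f_I$ is $O(\beta)$. This span has codimension three, and a curvature tensor in dimension three is determined by its Ricci contraction. So $\Rm$ and its derivatives are $O(\beta)$.

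It follows that the connection $(v,\eta)\mapsto(dv-\eta,\nabla\eta)$ on $\R\oplus T^*\Omega'$ has curvature $O(\beta)$. Trivialize it radially on finitely many small balls. The transition functions are constant up to $O(\beta)$, and by simple connectivity they can be normalized to be $1+O(\beta)$. Patching gives sections with derivative $O(\beta)$ and any prescribed value at one point. Prescribe the $1$-jets of $(y,z)$, take the first components, and average over $\Gamma$.
\end{proof}

\subsection{Formal solutions of the Einstein equation}
A \emph{background of order $d$} at $x\in\Sigma$ is an invariant metric $g_0$ near $x$, with polynomial inverse, such that
$$\Ric_{g_0}-\lambda g_0=O(|\cdot-x|^{d-2}),\qquad \Delta_{g_0}(y,z)=O(|\cdot-x|^{d-1}).$$
A constant metric has order $2$. The next lemma is a form of the formal solvability of the Einstein equation (cf.\ \cite{G}).

\begin{lemma}\label{lem-formal}
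A background of order $d$ becomes a background of order $d+1$ after a suitable homogeneous polynomial of degree $d$ is added to its inverse.
\end{lemma}
\begin{proof}
Let $\sigma$ and $v$ be the terms of degrees $d-2$ and $d-1$ in the two errors. Put $\mathsf b(h)=\dv h-\frac12\partial\tr h$. The Bianchi identity gives $\mathsf b(\sigma)=0$. Adding $h$ of degree $d$ to the metric changes $v$ by $-\mathsf b(h)$ and changes $\sigma$ by $-\frac12\bD h+\partial_{\rm sym}\mathsf b(h)$.

Solve $\bD h=2\sigma+2\partial_{\rm sym}v$. Then $v-\mathsf b(h)$ is harmonic. Each $\partial_\mu$ is onto on harmonic polynomials, so $v-\mathsf b(h)$ is the divergence of a diagonal harmonic tensor. Hence it equals $\mathsf b(h')$ for some harmonic $h'$. Average $h+h'$ over $\Gamma$.
\end{proof}

\section{A quadratic identity and a first rate of convergence}\label{sct-3}
For a system $f$ put $y_a=f_a$, $u=2f_0-|y|^2$ and $B=A_0-y_aA_a$. For the model system, $u=r^2$. We regard functions of $f$ as functions of $(y,u)$. A prime denotes $\partial_u$, and $\cL=\partial_a\partial_a+4\partial_u\,u\,\partial_u$. The symbol $\partial^2_{IJ}$ denotes second derivatives in the variables $f_I,f_J$.

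\begin{lemma}\label{lem-identity}
Let $\psi,Y_a$ be smooth functions of $(y,u)$ whose supports have compact preimage under $f$. Put $\xi=-\frac12\partial_aY_a-(u\psi)'$. Let $T^{IJ}(y,u)$ be the symmetric coefficients of the quadratic form
\begin{equation}\label{eq-T}
T^{IJ}\la A_I,A_J\ra=(\psi\delta_{ab}-\partial_aY_b)\la A_a,A_b\ra-(\partial_a\psi+2Y_a')\la A_a,B\ra-2\psi'|B|^2 .
\end{equation}
Then
\begin{equation}\label{eq-identity}
-\int\cL\xi=\int T^{IJ}\big(\la A_I,A_J\ra+\lambda\la\nabla f_I,\nabla f_J\ra\big)-\frac12\int\partial^2_{I'J'}T^{IJ}\,P_{IJ}P_{I'J'} .
\end{equation}
\end{lemma}
\begin{proof}
On functions of $(y,u)$ we have $\bD=\cL+4\partial_u$, and $\Delta(\Phi\circ f)=\bD\Phi+P_{IJ}\partial^2_{IJ}\Phi$. By \eqref{eq-P}, the right side of \eqref{eq-identity} is therefore $\int\frac12P_{IJ}\bD T^{IJ}$. Put
$$R_a=P_{a0}-y_bP_{ab},\qquad R_0=P_{00}-2y_aP_{a0}+y_ay_bP_{ab}.$$
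Expanding, we find that $\frac12P_{IJ}\bD T^{IJ}$ equals
$$-\bD(\psi')R_0+\big(4\partial_a\psi'-\tfrac12\partial_a\bD\psi-\bD(Y_a')\big)R_a+\big(\tfrac12\cL\psi\,\delta_{ab}+\partial_a\partial_b\psi-\tfrac12\partial_a\cL Y_b\big)P_{ab}.$$
We have $\la\nabla y_a,\nabla u\ra=2R_a$, $|\nabla u|^2=4u+4R_0$ and $\Delta u=8-2P_{aa}$. So the divergence theorem for $\Phi_a\nabla y_a$ and for $\Phi\nabla u$ gives
\begin{gather*}
\int\big(\partial_a\Phi_a+P_{ab}\partial_b\Phi_a+2R_a\Phi_a'\big)=0,\\
\int\big(4u\Phi'+8\Phi+2R_a\partial_a\Phi+4R_0\Phi'-2P_{aa}\Phi\big)=0 .
\end{gather*}
Add these two integrals with $\Phi=\frac14\cL\psi$ and $\Phi_a=\frac12\cL Y_a-\partial_a\psi$. Since $\partial_u\cL=\bD\partial_u$, the coefficients of $R_0$, $R_a$ and $P_{ab}$ all cancel. The remaining integrand is
$\frac12\cL\partial_aY_a+u(\cL\psi)'+2\cL\psi-\partial_a\partial_a\psi=-\cL\xi$.
\end{proof}

Let $\Theta(x,t)$ be $\Vol B_t(x)$ divided by the volume of a $t$-ball in hyperbolic $n$-space. It is nonincreasing in $t$. Put $\Lambda=10^3$ and
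$$\osc(x,t)=\Theta(x,t)-\Theta(x,\Lambda t)+t^2.$$
The next lemma is a version of the sharp Poisson approximation of \cite{CJN}.

\begin{lemma}\label{lem-poisson}
For small $t$ there is a uniformly Lipschitz function $f_x$ on $B_{200}(x)\subset t^{-1}X$, with $\Delta f_x=n$, such that $w=\frac12d_x^2-f_x$ satisfies
$$\int_{B_{200}(x)}\big(|w|+|\nabla w|+|\nabla^2f_x-g|^2\big)\lesssim\osc(x,t).$$
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty([0,\Lambda))$ be constant on $[0,1]$. Integration by parts against $\tau\mapsto\Vol B_\tau(x)$ gives
\begin{equation}\label{eq-radial}
\int\chi(d_x)=\Theta(x,t)\int_{\R^n}\chi(|\cdot|)+O(\osc(x,t)).
\end{equation}
The measure $\nu=n+Ct^2-\Delta(d_x^2/2)$ is nonnegative on $B_\Lambda(x)$. Test it with $\phi(d_x)$, where $\phi\ge0$ equals $1$ on $[0,500]$, and apply \eqref{eq-radial} to $\chi(\tau)=n\phi+\tau\phi'$. This gives $\nu(B_{500})\lesssim\osc$.

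Solve $\Delta f_x=n$ on $B_{500}$ with $w\in W^{1,2}_0$. Then $\Delta w$ has total mass $\lesssim\osc$. Solutions of $\Delta\phi=\dv Y$ with zero boundary values and bounded $Y$ are bounded, so duality gives $\|w\|_{W^{1,1}}\lesssim\osc$. Finally $|P_{00}|\lesssim|w|+|\nabla w|$ on $B_{400}$, and \eqref{eq-P} tested with a cut-off function gives the Hessian bound.
\end{proof}

If $X$ is $\delta$-conical at $(x_0,t)$, then singular points $x_0,\dots,x_m\in B_t(x_0)$ correspond to points near $\Sigma$. We call them \emph{$\tau$-independent} if, at unit scale, the projection of each to $\Sigma$ has distance at least $\tau$ from the affine span of the preceding projections.

\begin{proposition}\label{prop-density}
Given $\Gamma$ and $\tau$, the following holds for small $\delta$. Let $X$ be $\delta$-conical at $(x_0,t)$, let $x_0,\dots,x_m$ be $\tau$-independent, and put $\beta^2=\sum_i\osc(x_i,t)$. Then $B_{100}(x_0)\subset t^{-1}X$ carries a uniformly Lipschitz system with $\int(|A|^2+|P|^2)\lesssim\beta^2$. Up to a rotation, this system tends to the model as $\delta\to0$. Moreover,
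\begin{equation}\label{eq-density}
\big|\Theta(x_0,t)-|\Gamma|^{-1}\big|\lesssim\beta^2 .
\end{equation}
\end{proposition}
\begin{proof}
By (L1), $\beta\to0$ as $\delta\to0$. Take $f_0=f_{x_0}$. The harmonic functions $f_{x_0}-f_{x_a}$ tend to independent affine functions of $y$. So there are bounded affine combinations $f_a$ of them for which $P_{ab}$ and $P_{a0}$ have mean zero. Lemma \ref{lem-poisson}, \eqref{eq-P} and the Poincar\'e inequality give the bound for $A$ and $P$.

For $\xi$ supported in $\{|y|<5,\ u<20\}$ we claim that
\begin{equation}\label{eq-xi}
\int_X\cL\xi=\int_{C_\Gamma}\cL\xi+O(\beta^2).
\end{equation}
Only the values of $\xi$ on $\{u>-1\}$ matter here.

Suppose first that $\int_{u>0}\xi\,dy\,du=0$. Let $\phi(y)$ be a bump function of integral one, and put $\psi=-\phi(y)u^{-1}\int_0^u\int\xi\,dy\,du$. Then $\xi+(u\psi)'$ has zero $y$-integral for each $u$, so it equals $-\frac12\partial_aY_a$ with $Y$ supported in the same region. Lemma \ref{lem-identity}, applied on $X$ and on $C_\Gamma$, gives \eqref{eq-xi}.

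Suppose next that $\xi$ is supported in $\{|y|<1,\ 1<u<2\}$. Use the coordinates of Lemma \ref{lem-affine} on a shell containing this set. After a linear change, $g=\delta+O(\beta)$. Then $f_a$ and $f_0-\frac12(|y|^2+r^2)$ are affine functions of $y$ up to $O(\beta)$. Since $P=O(\beta)$, after a rigid motion of $\R^m$ the system is $O(\beta)$-close to the model. In the coordinates $(f_a,z\sqrt u/r)$ it is exactly the model, and $g=\delta+h$ with $\|h\|_{C^2}\lesssim\beta$.

The scalar curvature is $O(t^2)$, so its linearization gives
$$\int\big(\la h,\partial^2\xi\ra-\tr h\,\bD\xi\big)=O(\beta^2).$$
Here $\la h,\partial^2\xi\ra=2\xi'\tr h-P_{IJ}\partial^2_{IJ}\xi+O(\beta^2)$. The identity $\int\Delta_g\xi\,d\mathrm{vol}_g=0$ gives $-\int P_{IJ}\partial^2_{IJ}\xi=\frac12\int\tr h\,\bD\xi+O(\beta^2)$. Together these say that $\int\frac12\tr h\,\cL\xi=O(\beta^2)$, which is \eqref{eq-xi}. Every $\xi$ is a sum of functions of these two kinds.

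Now let $\xi$ be a nonincreasing function of $f_0$, equal to $1$ for $f_0\le2$ and to $0$ for $f_0\ge8$. Then $\cL\xi=\bD\xi-4\xi'$ is a function of $f_0$, and its integral over $\R^n$ is positive. By Lemma \ref{lem-poisson}, replacing $f_0$ by $\frac12d_{x_0}^2$ in \eqref{eq-xi} costs $O(\beta^2)$. So \eqref{eq-radial} gives \eqref{eq-density}.
\end{proof}

\begin{theorem}\label{thm-rate}
Up to a null set, $S_X$ is a countable union of compact sets $Z$, each with a group $\Gamma$ and an exponent $\alpha\in(0,\frac12)$, such that the following hold uniformly for $x\in Z$ as $t\to0$. The space $(t^{-1}X,x)$ converges to $C_\Gamma$. The ball $B_{100}(x)\subset t^{-1}X$ carries a uniformly Lipschitz system, converging to the model, with $\int|A|^2\lesssim t^\alpha$.
\end{theorem}
\begin{proof}
By (L2) and Egorov's theorem, it suffices to treat a compact set $Z$ on which the convergence to $C_\Gamma$ is uniform and which is $L$-bi-Lipschitz to a subset of $\R^m$. We identify $Z$ with that subset. A subset of $Z\cap B_t(x_0)$ lying within $\tau t$ of a hyperplane of $\Sigma$ has measure $\lesssim\tau t^m$, for small $t$. So any subset of measure $\gtrsim t^m$ contains points $x_1,\dots,x_m$ such that $x_0,\dots,x_m$ are $\tau$-independent, for a fixed $\tau$.

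The function $\Psi(x,t)=|\Gamma|^{-1}-\Theta(x,t)+t^2$ is positive and increasing in $t$. For such points, \eqref{eq-density} gives
\begin{equation}\label{eq-hole}
\Psi(x_0,t)\le C\sum_{i=0}^m\big(\Psi(x_i,\Lambda t)-\Psi(x_i,t)\big).
\end{equation}
For a $\Lambda$-adic cube $Q$ of side $\ell$ put $t_Q=2L\sqrt m\,\ell$ and $\Psi(Q)=\sup_{Z\cap Q}\Psi(\cdot,t_Q)$. This quantity does not increase on passing to subcubes. Fix an integer $J>8Cm$, and call $Q$ \emph{dense} if $|Q\setminus Z|\le\frac14\Lambda^{-mJ}|Q|$.

Let $Q$ be small and dense. At each point of $Z\cap Q$, the increments of $\Psi$ over the next $J$ scales add up to at most $\Psi(Q)$. So there is a subcube $Q'$, at most $J$ generations below $Q$, with
$$\int_{Z\cap Q'}\big(\Psi(\cdot,\Lambda t_{Q'})-\Psi(\cdot,t_{Q'})\big)\le|Q'|\,\Psi(Q)/J.$$
The integrand is at most $4\Psi(Q)/J$ on a subset of $Z\cap Q'$ of measure at least $|Q'|/2$. Given any $x_0\in Z\cap Q'$, choose $x_1,\dots,x_m$ in this subset. Then \eqref{eq-hole} gives
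$$\Psi(Q')\le\frac{C+1/2}{C+1}\,\Psi(Q).$$

In each cube $Q$ whose generation is a multiple of $J$, mark one subcube $J$ generations below it. Choose it inside $Q'$ if $Q$ is small and dense. The events of lying in a marked cube at successive stages are independent, each with probability $\Lambda^{-mJ}$. By the law of large numbers, almost every point lies in marked cubes with this frequency. At a density point of $Z$ all small cubes are dense. Hence there is $\alpha>0$ such that, for a.e.\ $x\in Z$, we have $\Psi(Q)\le C_xt_Q^\alpha$ for the cubes $Q$ containing $x$.

Given $t$, take $Q\ni x$ with $\Lambda t\le t_Q\le\Lambda^2t$, and apply Proposition \ref{prop-density} to independent points of $Z\cap Q\cap B_t(x)$. Passing to compact subsets makes the constants uniform.
\end{proof}

\section{Harmonic coordinates outside the bubbles}\label{sct-4}
Fix $Z$, $\Gamma$ and $\alpha$ as in Theorem \ref{thm-rate}.

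\begin{lemma}\label{lem-harmonic}
Let $x\in Z$, let $t_*$ be small, and let $v$ be harmonic and $1$-Lipschitz on $B_{2t_*}(x)$. Put $H(t)=t(\avg_{B_t(x)}|\nabla^2v|^2)^{1/2}$. Then $H(t)\lesssim(t/t_*)^{1/2}H(t_*)+t^{\alpha/2}$ for $t\le t_*$.
\end{lemma}
\begin{proof}
It suffices to show, for each fixed small $\theta$ and all small $t$, that $H(\theta t)\le C\theta H(t)+C_\theta t^{\alpha/2}$. Rescale by $t^{-1}$ and let $f$ be the system of Theorem \ref{thm-rate}. Subtract from $v$ a bounded affine combination of the $f_a$, so that $v$ and $\la\nabla v,\nabla f_a\ra$ have mean zero on $B_1$. This accounts for the term $C_\theta t^{\alpha/2}$.

Now take any sequence of such functions with $t\to0$, normalized by $\|\nabla v\|_{L^2(B_1)}+\|\nabla^2v\|_{L^2(B_1)}=1$. By the Sobolev inequality, $|\nabla v|^2$ is uniformly integrable. A subsequence converges, locally uniformly and with convergence of the energy, to an invariant harmonic function $v_\infty$ on the unit ball of $\R^n$. If $\|\nabla^2v\|_{L^2}\to0$, then $v_\infty$ is a nonconstant affine function of $y$, which contradicts the mean zero condition. So $H(t)\ge C^{-1}$.

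On $B_{4\theta}$ the function $v_\infty$ is within $C\theta^2$ of an affine function of $y$. Apply Bochner's formula to the difference between $v$ and the corresponding combination of the $f_a$. This gives $\limsup H(\theta t)\le C\theta$, as required.
\end{proof}

Fix a unit vector $\mathbf e\in\R^4$.

\begin{proposition}\label{prop-chart}
Let $x_*\in Z$ and $0<\epsilon<\alpha/4$. There are a neighborhood $U$ of $x_*$, a harmonic Lipschitz map $y:U\to\R^m$, a Lipschitz function $s\ge0$ on $\R^m$, a closed set $\cC\subset U$, and coordinates $(y,z)$ identifying $U\setminus\cC\subset R_X$ with $\{|y|<c_1,\ s(y)<r<c_2\}/\Gamma$, with the following properties.
\begin{enumerate}[\rm(1)]
\item The coordinates are harmonic. In them $g$ is close to $\delta$ and of class $C^\epsilon$, and $|\partial^jg|\lesssim r^{\epsilon-j}$ for $j\ge1$ and $r>\frac32s$.
\item Each $p\in\cC$ lies within $Cs(y(p))$ of the point $(y(p),2s(y(p))\mathbf e)$, understood as a limit if $s(y(p))=0$.
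\item For $x\in Z\cap U$ we have $s(y(x))=0$ and $t^2\avg_{B_t(x)}|\nabla^2y|^2\lesssim t^\alpha$.
\item Let $x\in Z\cap U$ and let $\sigma<t$ be small. If $\Delta f_0=n$ and $\Lip f_0\lesssim t$ on $B_{Ct}(x)$, then
$$\int_{|y-y(x)|<t}s^4\lesssim t^m\sigma^4+\sigma^{-3\epsilon}\int_{B_{Ct}(x)}\big(t|\nabla^2y|+|\nabla^2f_0-g|-\sigma^{2\epsilon}\big)_+^2 .$$
\end{enumerate}
\end{proposition}
\begin{proof}
We choose a small $\theta$ in Step 3, and afterwards a very small $t_0$. Put $t_j=\theta^jt_0$ and $\Lambda_1=100/\theta$. Let $y$ be the harmonic part of the system of Theorem \ref{thm-rate} at $(x_*,\Lambda_1t_0)$, scaled back to $X$, with $y(x_*)=0$. Define
$$e(p,t)=\inf\ \avg_{B_t(p)}\big((t+\Lip f_0)^2|\nabla^2y|^2+|\nabla^2f_0-g|^2\big),$$
where the infimum is over Lipschitz solutions of $\Delta f_0=n$ on $B_t(p)$. By Theorem \ref{thm-rate} and Lemma \ref{lem-harmonic}, with a constant independent of $t_0$,
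\begin{equation}\label{eq-e}
e(x,t)\lesssim t^\alpha\qquad\text{for }x\in Z\cap B_{20t_0}(x_*),\ t\le10\Lambda_1t_0 .
\end{equation}

\emph{Step 1. The induction.} We construct open sets $\{|y|<10t_0\}=V_0\supset V_1\supset\cdots$ and charts $(y,z_j)$ with inverses $\Phi_j$. Up to a negligible displacement of its inner boundary, the domain of $\Phi_j$ is $\bigcup_{i\le j}\{y\in V_i,\ \theta^2t_i<r<10t_0\}/\Gamma$. Let $U_0$ be the image of $\Phi_0$ together with the region that it encloses over $V_0$. We require:
\begin{enumerate}
\item[(a$_j$)] $|\nabla^2y|+|\nabla^2z_j|\le C_1r^{\epsilon-1}$ on the whole chart, and $|\nabla^2z_j|\le M_j:=C_2t_j^{\epsilon-1}$ on $\{y\in V_j,\ r<t_j\}$;
\item[(b$_j$)] if $p\in U_0$, $y(p)\in V_j$ and $p\notin\Phi_j(\{r>t_{j+1}\})$, then $p$ lies within $3t_{j+1}$ of $\Phi_j(y(p),t_{j+1}\mathbf e)$.
\end{enumerate}
For $j=0$ these follow from Lemma \ref{lem-affine} and the closeness to $C_\Gamma$. Integrating (a$_j$) in $r$ shows that in every chart $g\to\delta$ as $t_0\to0$.

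Given stage $j$, put $t=t_{j+1}$. A point $\eta$ with $B_{20t}(\eta)\subset V_j$ is \emph{good} if $e(\Phi_j(\eta,t\mathbf e),100t)<t^{2\epsilon}$. Otherwise it is \emph{bad of generation $j+1$}. Let $V_{j+1}$ be the set of points at distance $>30t$ from these bad points and from the complement of $V_j$.

\emph{Step 2. The geometry at a good point.} Let $\eta$ be good, and let $f_0$ be a function showing this. Translate $\eta$ to $0$ and rescale by $t^{-1}$. Subtract from $f_0$ an affine function of $y$, so that on the shell $\{|y|<20,\ \frac12<r<5\}$ the means of $f_0$ and of its $y$-derivatives are those of the model. The linear part subtracted is $\lesssim\Lip f_0$, so the system $(f_0,y)$ still has $\|A\|_{L^2}\lesssim t^\epsilon$. By the Poincar\'e inequality and $\Gamma$-invariance, it is close to the model on the shell and bounded on the ball.

Consider any limit of such balls as $t_0\to0$. In the limit $A=0$, and hence $P=0$. By the rigidity of warped products \cite{CC96}, the limit agrees on $B_{50}$ with a cone $\R^m\times C(Y)$, and the system is the model system of this cone. By (L1), the connected space $Y$ is a smooth $3$-manifold. Because of the shell, $Y=S^3/\Gamma$.

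So for small $t_0$ the ball is as close to $C_\Gamma$ as we wish. Together with (b$_j$), this will give (b$_{j+1}$). Lemma \ref{lem-affine} provides a chart $(y,z_\eta)$ on $\{|y-\eta|<10t,\ \theta^2t/4<r<4t\}$ with
$$|\nabla^2y|+|\nabla^2z_\eta|\le C_\theta t^{\epsilon-1}.$$

\emph{Step 3. Patching.} Put $M'=M_j+C_\theta t^{\epsilon-1}$. On their common shell, $z_j$ and $z_\eta$ are equivariant and have Hessians at most $M'$. Compose $z_\eta$ with a linear map commuting with $\Gamma$, so that
$$|z_\eta-z_j|+t|\nabla(z_\eta-z_j)|\le CM't^2 .$$
The same bound then holds for $z_\eta-z_{\eta'}$ on overlaps. Here $C$ does not depend on $\theta$, because the shells are uniformly quasiconvex.

Choose a $t$-net in $V_{j+1}$; its points $\eta$ are good. Choose cut-off functions $\phi_\eta(y)$, supported in $B_{3t}(\eta)$, whose sum is at most $1$ and equals $1$ on $V_{j+1}$. Let $\chi$ equal $1$ for $|z_j|\le t$ and in the enclosed region, and $0$ for $|z_j|\ge2t$. Put
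$$z_{j+1}=\Big(1-\chi\sum\phi_\eta\Big)z_j+\chi\sum\phi_\eta z_\eta .$$
Over $V_{j+1}$ this is defined down to $r=\theta^2t$. Where it differs from $z_j$ it is $C^1$-close to $z_\eta$, and the new part of each $y$-fiber lies in a single local chart. So $(y,z_{j+1})$ is a chart. On the modified region, $|\nabla^2z_{j+1}|\le C_0M'$ with $C_0$ independent of $\theta$. Choose $\theta$ with $C_0\theta^{1-\epsilon}\le\frac12$, then $C_2=2C_0C_\theta$, and then $C_1$ large. This gives (a$_{j+1}$).

\emph{Step 4. The radius of the tube.} Put
$$s(y)=\sup\{(\Lambda_1t_j-|y-\eta|)_+:\ \eta\text{ is bad of generation }j\ge1\},$$
and $s=0$ if there are no bad points. Let $y\in V_i\setminus V_{i+1}$ with $|y|<9t_0$. Unwinding the definition of the sets $V_j$, we find a bad point of some generation $j\le i+1$ within $60t_j$ of $y$. So $s(y)\ge50t_i$. Therefore the charts stabilize to a chart on $\{r>s\}$. Let $\cC$ be its complement. Property (2) follows from (b$_j$) with $t_{j+1}$ comparable to $s$.

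Let $x\in Z$ be near $x_*$. We claim that no bad point of generation $j$ lies within $2\Lambda_1t_j$ of $y(x)$. If this holds up to generation $j$, then $V_j\supset B_{\Lambda_1t_j}(y(x))$. As $x$ is singular, (b$_j$) applies to it. So the balls tested at generation $j+1$ for $|\eta-y(x)|\le2\Lambda_1t_{j+1}$ lie in $B_{10\Lambda_1t_{j+1}}(x)$, and these $\eta$ are good by \eqref{eq-e}. This proves the claim and (3).

For (4), the generations with $t_j\le\sigma$ contribute $\lesssim t^m\sigma^4$. Each other generation contributes $\lesssim t_j^n$ times the size of a maximal $t_j$-separated set of the relevant bad points. By the claim these points have $\Lambda_1t_j\le t$, so their test balls lie in $B_{Ct}(x)$. Within one generation the test balls have bounded overlap. On each of them the integrand in (4) has mean $\gtrsim\sigma^{2\epsilon}$, by the definition of a bad point. There are $\lesssim|\log\sigma|$ such generations, and (4) follows.

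\emph{Step 5. Harmonic coordinates.} Since $|\partial g|\lesssim r^{\epsilon-1}$ and $s$ is Lipschitz, $g$ is $C^\epsilon$ on $\{r>s\}$. Extend it to an invariant $C^\epsilon$ metric, close to $\delta$, on the Euclidean ball of radius $5t_0$. Replace $z$ by the functions that are harmonic for this metric and have the same boundary values. They are equivariant, and $C^{1,\epsilon}$-close to $z$ by Schauder theory. Replace $s$ by $4s$ and shrink $U$. The derivative bounds in (1) follow from the Einstein equation in harmonic coordinates.
\end{proof}

\section{The energy of the bubbles}\label{sct-5}
Fix a large integer $M$, and put
$$c=\frac{\alpha}{20n},\qquad\epsilon=\frac{c}{6M}.$$
Fix a chart as in Proposition \ref{prop-chart}, and replace $Z$ by a compact neighborhood of $x_*$ in $Z\cap U$. By (2) and (3), $y$ is bi-Lipschitz on $Z$, so we regard $Z$ as a subset of $\Sigma$.

Let $K=\cC\cup\{r\le3s\}$. Let $\zeta$ be a function of $r/s$ that vanishes on $\cC\cup\{r\le2s\}$ and equals $1$ off $K$, with $|\nabla\zeta|\lesssim1/r$. Then
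$$\pi=(y,\zeta z):U\to\R^n/\Gamma$$
is Lipschitz. For $x\in Z$ let $D_t(x)=\{|y-y(x)|<t,\ r<t\}$, and let $U_t(x)$ be the union of the parts of $D_t(x)\setminus K$ and of $K$ over $|y-y(x)|<t$. By (2), $B_{t/C}(x)\subset U_t(x)\subset B_{Ct}(x)$. The part of $K$ over a ball of radius comparable to $s$ has diameter $\lesssim s$. Hence a Vitali covering gives
$$\Vol(K\cap U_t(x))\lesssim\int_{|y-y(x)|<Ct}s^4 .$$

\begin{definition}
Let $0<k\le M-1$. Property $(H_k)$ holds at $x\in Z$ if there is a background $g_0$ of order $M$ at $x$, with inverse of degree at most $M$, such that for small $t$
$$\int_{U_t(x)\setminus K}|g-g_0|+\int_{|y-y(x)|<t}s^4\lesssim t^{n+k}.$$
\end{definition}

Proposition \ref{prop-chart}(3),(4) with $\sigma=t^M$, together with Theorem \ref{thm-rate}, gives
\begin{equation}\label{eq-s0}
\int_{|y-y(x)|<t}s^4\lesssim t^{n+\alpha-c/2}.
\end{equation}
So $(H_\epsilon)$ holds on $Z$, by Lemma \ref{lem-formal} applied to the constant metric $g(x)$.

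\subsection{Comparison with the background}
Suppose that $(H_k)$ holds at $x$. To \emph{work at $(x,t)$} means to move $x$ to $0$, apply the positive linear map that makes $g_0(0)=\delta$, and rescale by $t^{-1}$. This linear map commutes with $\Gamma$ and preserves the splitting $\R^m\times\R^4$. We then write $D_R$ and $U_R$ for the rescaled sets, and we put
$$h=g^{-1}-g_0^{-1},\qquad F=t^k|\log t|.$$
Integrals in coordinates are taken over the quotient by $\Gamma$, and $\nabla_0$, $\Delta_0$ refer to $g_0$. On bounded sets we have:
\begin{itemize}
\item $|\lambda|\lesssim t^2$, $\Vol K\lesssim t^k$ and $s\lesssim t^{k/n}$;
\item $\|g_0-\delta\|_{C^j}\lesssim t$, and $r^j|\partial^j(g-\delta)|\lesssim t^\epsilon$ for $r>\frac32s$;
\item $g_0$ is Einstein, and the coordinates are $g_0$-harmonic, up to $O(t^M)$ in every $C^j$.
\end{itemize}

The letter $\omega$ denotes a function, varying from line to line, such that $0\le\omega\lesssim1$, $\omega\ge1$ on $K$, and $\int\omega\lesssim F$. A \emph{Whitney ball} is a coordinate ball whose radius is a small fixed multiple of $r$. Whitney balls whose doubles meet $K$ have total volume $\lesssim\int s^4$. On the others, subtract the equations for $g^{-1}$ and $g_0^{-1}$ in harmonic coordinates. Interior estimates give $\sup_Br^j|\partial^jh|\lesssim\avg_{2B}|h|+t^M$. Consequently, off $K$,
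\begin{equation}\label{eq-h}
|h|+r|\partial h|+r^2|\partial^2h|\le\omega,\qquad r^2|\bD h|\lesssim t^\epsilon\omega+t^M .
\end{equation}

\begin{lemma}\label{lem-compare}
Let $\Delta f$ be constant on $U_{4R}$, with $|f|+|\Delta f|\le1$. There is an invariant function $f^0$ on $D_{2R}$, bounded in every $C^j$, with $\Delta_0f^0=\Delta f$, such that $w=f-f^0\circ\pi$ and $\hat A=\nabla^2f-\zeta\nabla_0^2f^0$ satisfy the following on $U_R$.
\begin{enumerate}[\rm(1)]
\item $|w|+|\nabla w|+\zeta r|\hat A|\le\omega$, and $|\hat A|\lesssim Fr^{-n-1}$ where $r\ge10\max s$.
\item $\int|\hat A|^2\lesssim F$.
\item $|\int\zeta\la\varphi,\hat A\ra|\lesssim F$ for every invariant symmetric $2$-tensor $\varphi$ supported in $D_R$ with $|\varphi|+|\partial\varphi|+r|\partial^2\varphi|\le1$.
\end{enumerate}
For $f=y_a$ the estimates hold with $f^0=y_a$.
\end{lemma}
\begin{proof}
(1) Extend $f$ from $\{r>2s\}$ to an invariant Lipschitz function $\tilde f$ on the Euclidean ball of radius $3R$. Let $f^0$ solve $\Delta_0f^0=\Delta f$ there, with the boundary values of $\tilde f$. For an invariant Lipschitz function $\phi$ vanishing on the boundary, test the equation for $f$ with $\phi\circ\pi$. This gives
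$$\Big|\int\la\nabla_0(\tilde f-f^0),\nabla_0\phi\ra_{g_0}\,d\mathrm{vol}_{g_0}\Big|\lesssim t^k\Lip\phi .$$
Choose $\phi$ with $\Delta_0\phi=\operatorname{sign}(\tilde f-f^0)/(r+t^M)$. The gradient bound for the Green function gives $\Lip\phi\lesssim|\log t|$. Hence $\int|\tilde f-f^0|/(r+t^M)\lesssim F$.

Off $K$ we have $\Delta w=-h^{\mu\nu}\partial_\mu\partial_\nu f^0+O(t^M)$. So on a Whitney ball $B$ whose double misses $K$,
$$\sup_B\big(|w|/r+|\nabla w|+r|\hat A|\big)\lesssim\avg_{2B}\big(|w|/r+|h|\big)+t^M.$$
Sum this over the balls with $r\ge t^M$. On the remaining set, whose volume is $\lesssim F$, the quantities in (1) are bounded.

(2), (3) For $\varphi$ as in (3), but supported in $D_{2R}$, we first show that
\begin{equation}\label{eq-weak}
\Big|\int\zeta\la\varphi,\nabla^2f\ra-\int\la\varphi,\nabla_0^2f^0\ra_{g_0}d\mathrm{vol}_{g_0}\Big|\lesssim F+\int(|\varphi|\circ\pi)\,\omega\,|\hat A| .
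\end{equation}
By invariance, $\varphi_{ai}=0$ on $\Sigma$. Hence
$$\varphi=\varphi_{ab}\,dy_a\otimes dy_b+\nabla_0\eta+\varphi',\qquad\eta=\varphi_{ij}z_j\,dz_i,$$
where $|\varphi'|\lesssim r$ and $|\partial\varphi'|\lesssim1$. We remove the second derivatives of $f$ from each of the three terms.
\begin{itemize}
\item In the first term, replace $\zeta\varphi_{ab}$ by $\varphi_{ab}\circ\pi$. Then integrate by parts on $X$, using
\begin{align*}
2\nabla^2f(\nabla y_a,\nabla y_b)={}&\nabla y_a\cdot\nabla\la\nabla f,\nabla y_b\ra+\nabla y_b\cdot\nabla\la\nabla f,\nabla y_a\ra\\
&-\nabla f\cdot\nabla\la\nabla y_a,\nabla y_b\ra .
\end{align*}
\item In the second term, use $\zeta\nabla_0\eta=\nabla(\zeta\eta)+O(\omega|\varphi|)$ and $\dv\nabla^2f=\lambda\,df$.
\item The third term equals $-\int\la\dv(\zeta\varphi'),df\ra$.
\end{itemize}
The two replacements cost at most the right side of \eqref{eq-weak}. The resulting integrands are bounded. By \eqref{eq-h} and (1), they differ by $O(\omega)$ from the same expressions in $g_0$ and $f^0$. The same integrations by parts hold for $g_0$ up to $O(t^M)$. This proves \eqref{eq-weak}.

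Let $\chi$ be a cut-off function, equal to $1$ on $D_R$, that depends only on $y$ near $\Sigma$. Bochner's formula expresses $\int\chi^2|\nabla^2f|^2$ through $|\nabla f|^2$ and $\Delta\chi^2=g^{\mu\nu}\partial_\mu\partial_\nu\chi^2$. So this integral equals its background value up to $O(F)$. Expand $\int\chi^2|\hat A|^2$ and use \eqref{eq-weak} with $\varphi=\chi^2\nabla_0^2f^0$. We get $\int\chi^2|\hat A|^2\lesssim F+\int\chi^2\omega|\hat A|$, which implies (2). Now (2) and \eqref{eq-weak} give (3).
\end{proof}

\subsection{Decay of the energy}
Write $\hat A_a=\nabla^2y_a-\zeta\nabla_0^2y_a$.

\begin{proposition}\label{prop-energy}
Suppose that $(H_k)$ holds a.e.\ on $Z$. Then for a.e.\ $x\in Z$, working at $(x,t)$,
$$\int_{U_1}|\hat A_a|^2\lesssim t^{k+c},\qquad\int_{|y|<1}s^4\lesssim t^{k+c/2}.$$
\end{proposition}
\begin{proof}
If $k<\alpha/4$, this follows from Proposition \ref{prop-chart}(3) and \eqref{eq-s0}. So let $k\ge\alpha/4$, and put $\kappa=t^{\alpha/10}$. Then $F\le\kappa^2$ for small $t$. The points where $(H_k)$ holds, with given bounds for its constants and for the coefficients of $g_0$, form a compact set $Z'$. Countably many such sets cover almost all of $Z$. So it suffices to treat density points of $Z'$. All constants below are uniform on $Z'$.

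Work at $(x,t)$ with $x\in Z'$. Theorem \ref{thm-rate} gives $f_0$ on $U_{100}$ with $\|\nabla^2f_0-g\|_{L^2}\lesssim t^{\alpha/2}$. Let $f_0^0$ be given by Lemma \ref{lem-compare}. Subtract from both the same affine function of $y$, so that $f_0^0$ vanishes to first order at $0$.

Consider the system $f=(f_0,y)$. Let $A^0_I$ and $P^0_{IJ}$ be the errors of $f^0=(f_0^0,y)$ with respect to $g_0$. By Lemma \ref{lem-compare}(2), $\|A_0^0\|_{L^2}\lesssim\kappa$. Elliptic estimates then show that $f^0$ is within $O(\kappa)$ of the model in every $C^j$. So $A^0$ and $P^0$ are $O(\kappa)$ in every $C^j$. The tensors
$$\hat A_I=A_I-\zeta A_I^0,\qquad\hat B=\hat A_0-y_a\hat A_a$$
satisfy the estimates of Lemma \ref{lem-compare}. Define measures on $\{|y|<1\}$ by pushing forward from $U_1$:
$$E_{ab}=y_*\big(\la\hat A_a,\hat A_b\ra\,d\mathrm{vol}\big),\quad q_a=y_*\big(\la\hat A_a,\hat B\ra\,d\mathrm{vol}\big),\quad V=y_*\big(|\hat B|^2d\mathrm{vol}\big).$$
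Let $\mathcal E(x,t)\lesssim F$ be the total mass of $V+\tr E$. Put $\ell=F^{1/(4n+4)}$. By Lemma \ref{lem-compare}(1),
\begin{equation}\label{eq-off}
\int_{r\ge\ell}|\hat A_I|^2\lesssim F^{3/2}.
\end{equation}
In the rest of this proof, $\approx$ means equality up to $O(t^{k+c})$.

\begin{claim}\label{clm-system}
For every fixed $\phi\in C_c^\infty(\{|y|<1\},\R^m)$,
\begin{gather}
4\int\phi_a\,dq_a\approx\int\dv\phi\,dV,\label{eq-sys1}\\
\int\big(\partial_a\phi_b+\tfrac12\dv\phi\,\delta_{ab}\big)\,dE_{ab}\approx\frac18\int\bD\dv\phi\,dV.\label{eq-sys2}
\end{gather}
\end{claim}

To prove this, let $\Phi=(\phi^0(y)+u\phi^1(y))\chi(u)$, where $\chi=1$ near $0$ and $\chi$ is supported in $(-\frac12,\frac12)$. Take $Y=(u\Phi)'$ and $\psi=-\frac12\dv_y\Phi$ in Lemma \ref{lem-identity}. Then $\xi=0$. The identity also holds for $(g_0,f^0)$ up to $O(t^M)$, and we subtract the two.

By Lemma \ref{lem-compare}(1), the coefficients evaluated at $f$ and at $f^0\circ\pi$ differ by $O(\omega)$. The terms containing $\lambda$ therefore differ by $O(t^2F)$. The terms quadratic in $A^0$ or $P^0$ cancel up to $O(\kappa^2F)$. The cross terms $\zeta\la A^0,\hat A\ra$ contribute $O(\kappa F)$, by Lemma \ref{lem-compare}(2),(3).

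Put $p=P-P^0\circ\pi$. Then $|p|\le\omega$, so the cross terms $P^0p$ contribute $O(\kappa F)$. By \eqref{eq-P}, $|\nabla p|\lesssim|\hat A|+\omega$. Interpolation between $L^1$ and the Sobolev inequality gives $\int p^2\lesssim F^{1+2/(n+2)}$. We conclude that $\int T^{IJ}(y,u)\la\hat A_I,\hat A_J\ra\approx0$.

The function $f_0-f_0^0\circ\pi$ is Lipschitz with $L^1$-norm $\lesssim F$, so it is $O(F^{1/(n+1)})$. Hence $|u|\lesssim\ell^2+\kappa$ outside $\{r\ge\ell\}$. By \eqref{eq-off} we may replace $T(y,u)$ by $T(y,0)$. Now use \eqref{eq-T}. The choice $\phi^0=0$, $\phi^1=\phi$ gives \eqref{eq-sys1}. The choice $\phi^0=\phi$, $\phi^1=0$ shows that the left side of \eqref{eq-sys2} is $\approx\frac12\int\partial_a\dv\phi\,dq_a$. With \eqref{eq-sys1}, this proves the claim.

\begin{claim}\label{clm-change}
Fix $\tau\in(0,\frac12]$, and let $x'\in Z'$ have coordinate $y'$ with $|y'|\le\frac12$. When tested against a fixed smooth function of compact support, the measures $E$ and $V$ belonging to $(x',\tau t)$ agree, up to $O_\tau(t^{k+c})$, with the images of $\tau^{2-n}E$ and $\tau^{-n}V$ under $y\mapsto(y-y')/\tau$.
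\end{claim}

To prove this, express all objects at the scale of $(x,t)$, and mark those belonging to $(x',\tau t)$ with a prime. Both backgrounds approximate $g$, and their inverses are polynomials of bounded degree. So they differ by $O(t^k)$ in every $C^j$. In particular the two linear normalizations differ by $O(\kappa)$, and $\|\hat A_a'-\hat A_a\|_{L^2}\lesssim\kappa F^{1/2}$.

The function $v=f_0'-(f_0-y'\cdot y+\frac12|y'|^2)$ is harmonic and has $L^1$-norm $O(\kappa)$. So it is $O(\kappa)$ on a smaller set. Lemma \ref{lem-compare}, applied to a multiple of $v$, gives a tensor $\hat A_v$ with $\|\hat A_v\|_{L^2}\lesssim\kappa F^{1/2}$. Now
$$\hat A_0'-(\hat A_0-y_a'\hat A_a)-\hat A_v=\zeta H,$$
where $H$ is bounded in every $C^j$. By Lemma \ref{lem-compare}(1), $\int\zeta^2r|H|\lesssim F$, and interpolation gives $|H|\lesssim F^{3/4}$. Hence $\|\hat B'-\hat B\|_{L^2}\lesssim(\kappa F)^{1/2}$. The claim follows from the Cauchy--Schwarz inequality and \eqref{eq-off}.

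\smallskip
\emph{The monotone quantity.} Let $\cD=y\cdot\partial_y$, and let $\gamma$ be a smooth radial function with compact support in $\{0<|y|<1\}$. The measure
$$\mathsf S=y_*(|\hat A_0|^2d\mathrm{vol})=V+2y_aq_a+E(y,y)$$
is nonnegative. Equation \eqref{eq-sys1} with $\phi=|y|^{-n}\gamma\,y$ gives
$$\int|y|^{-n}\gamma\,d\mathsf S\approx\int|y|^{-n}\Big(\gamma\,dE(y,y)+\tfrac12(\cD-2)\gamma\,dV\Big).$$
Equation \eqref{eq-sys2} with $\phi=|y|^{2-n}\gamma\,y$ gives
\begin{multline*}
\int|y|^{-n}\Big(\tfrac12|y|^2\cD\gamma\,d\tr E+(\cD-m-2)\gamma\,dE(y,y)\Big)\\
\approx\frac18\int|y|^{-n}(\cD-m-2)(\cD-4)(\cD-2)\gamma\,dV .
\end{multline*}
Since $4(m+2)-(\cD-m-2)(\cD-4)=(m+6-\cD)\cD$, these combine to
\begin{equation}\label{eq-mono}
(m+2)\int|y|^{-n}\gamma\,d\mathsf S\approx W[\cD\gamma],
\end{equation}
where
$$W[\chi]=\int|y|^{-n}\Big(\chi\,\big(\tfrac12|y|^2d\tr E+dE(y,y)\big)+\tfrac18(m+6-\cD)(\cD-2)\chi\,dV\Big).$$

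Fix a nonzero radial function $\chi\ge0$ supported in $\{\frac12<|y|<1\}$, and write $W(x,t)=W[\chi]$. There is a compactly supported $\gamma\ge0$ with $\cD\gamma=\chi(2\,\cdot)-\chi$. So \eqref{eq-mono} and Claim \ref{clm-change} give $W(x,t)\le W(x,t/2)+Ct^{k+c}$. Also $|W(x,t)|\lesssim F\to0$. Summing over dyadic scales, we obtain
\begin{equation}\label{eq-W}
W(x,t)\le Ct^{k+c}\qquad\text{for all }x\in Z'.
\end{equation}

\emph{Averaging.} Put $k_1=\frac12|y|^{2-n}\chi\ge0$ and $k_2=\frac18|y|^{-n}(m+6-\cD)(\cD-2)\chi$. For functions $\phi$ supported away from $0$ we have $\int_{\R^m}|y|^{-n}\cD\phi=4\int_{\R^m}|y|^{-n}\phi$. Hence
$$\int k_2=\frac{m+2}4\int|y|^{-n}\chi>0 .$$
Let $x$ be a density point of $Z'$. Apply \eqref{eq-W} at $(x',\tau t)$, use Claim \ref{clm-change}, and drop the nonnegative term $E(y,y)$. For $y'\in Z'$ with $|y'|\le\frac12$ we get
$$\tau^2\int k_1\Big(\frac{y-y'}\tau\Big)d\tr E+\int k_2\Big(\frac{y-y'}\tau\Big)dV\le C_\tau t^{k+c}.$$
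The other points $y'$ have measure $o(1)$ as $t\to0$, and at them the left side is at most $C_\tau\mathcal E$.

Multiply by $\tau^{-m}\phi(y')$, with $\phi\ge0$, and integrate in $y'$. First take $\phi=1$ on $B_{1/4}$, supported in $B_{1/2}$. Since $k_2$ is radial, $\tau^{-m}k_2(\cdot/\tau)*\phi=(\int k_2)\phi+O(\tau^2)$. Thus
$$V(B_{1/4})\le\big(C\tau^2+C_\tau o(1)\big)\mathcal E+C_\tau t^{k+c}.$$
Next take $\tau=\frac1{100}$ and $\phi=1$ on $B_{1/6}$, supported in $B_{1/5}$. This gives
$$\tr E(B_{1/8})\lesssim V(B_{1/4})+o(1)\mathcal E+t^{k+c}.$$
Choose $\tau$ small in the first estimate. By the $L^2$ bounds in the proof of Claim \ref{clm-change}, for small $t$,
$$\mathcal E(x,t/8)\le8^{-M}\mathcal E(x,t)+Ct^{k+c}.$$
Hence $\mathcal E(x,t)\lesssim t^{k+c}$, which contains the first assertion.

Finally, apply Proposition \ref{prop-chart}(4) with $\sigma=t^M$. Since $|A^0|\lesssim\kappa\ll\sigma^{2\epsilon}=t^{c/3}$, the integrand there is $\lesssim\sum_I|\hat A_I|^2$. As $\sigma^{-3\epsilon}=t^{-c/2}$, the second assertion follows.
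\end{proof}

\section{Proof of the main theorems}\label{sct-6}

\begin{proposition}\label{prop-improve}
Let $k\le M-2$. Suppose that $(H_k)$ and the conclusion of Proposition \ref{prop-energy} hold at $x$. Then $(H_{k'})$ holds at $x$ for every non-integer $k'\in(k,k+\epsilon/4]$.
\end{proposition}
\begin{proof}
Work at $(x,t)$, and write $h$ for $\zeta h$. In this proof, $\approx$ means equality up to $O(t^{k+\epsilon/2})$. By hypothesis,
\begin{equation}\label{eq-small}
t^\epsilon F+t^M+\Vol(K\cap U_1)+\int_{U_1}\big(|\hat A_a|^2+\omega|\hat A_a|\big)\approx0 .
\end{equation}
We show that $h$ is almost harmonic across the tube, in the sense that
\begin{equation}\label{eq-harm}
\int\la h,\bD\varphi\ra\approx0 .
\end{equation}
We first treat four kinds of invariant symmetric tensors $\varphi$ with compact support in $D_1$.

(i) \emph{Gauge tensors.} Put $\mathcal G\xi=\partial_{\rm sym}\xi-\frac12(\dv\xi)\delta$. Let $\xi$ be an invariant Lipschitz vector field with compact support. Test $\Delta y_a=0$ with $\xi_a\circ\pi$, and test $\Delta z_i=0$ with $\zeta\xi_i$. The latter is Lipschitz because $\xi_i=O(r)$. Subtract the same identities for $g_0$. The linearization of $\sqrt{\det g}\,g^{-1}$ is $h-\frac12(\tr h)\delta$, so
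\begin{equation}\label{eq-gauge}
\int\la h,\mathcal G\xi\ra\approx0 .
\end{equation}
Hence \eqref{eq-harm} holds for $\varphi=\mathcal G\xi$ with $\xi\in C^3$.

(ii) \emph{Tangential tensors.} Let $\phi\in C^2$ depend only on $y$ for $r\le\frac12$. By \eqref{eq-P},
$$\int P_{ab}\,g^{\mu\nu}\partial_\mu\partial_\nu\phi=2\int\phi\,\big(\la A_a,A_b\ra+\lambda\la\nabla y_a,\nabla y_b\ra\big).$$
Subtract the same identity for $g_0$. On the left we get $\int h^{ab}\bD\phi$, up to the errors in \eqref{eq-small}. Since $\nabla_0^2y_a=O(t)$, Lemma \ref{lem-compare}(3) bounds the right side by $C\sum_a\int|\hat A_a|^2+CtF$. So \eqref{eq-harm} holds for $\varphi=\phi\,dy_a\,dy_b$.

(iii) \emph{Rotational tensors.} Let $J$ be a skew matrix commuting with $\Gamma$. Let $\xi=\phi(y,r)Jz$, where $|\phi|+|\partial\phi|+r|\partial^2\phi|\lesssim1$. Since $\dv A_a=\lambda\,dy_a$ vanishes on $\xi$,
$$0=\int\la A_a,\nabla(\zeta\xi)\ra=\frac12\int\phi\,\la A_a,L_{\zeta Jz}g\ra+\int\zeta A_a(\nabla\phi,Jz).$$
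Subtract the same identity for $g_0$. We have $L_{\zeta Jz}g=\zeta L_{Jz}g_0+O(\omega)$ and $L_{Jz}g_0=O(t)$. So, by Lemma \ref{lem-compare}(3) and \eqref{eq-small}, the first integrals cancel up to negligible terms.

In the second integral, $A_a$ is minus the Christoffel symbol with upper index $a$. Since $|Jz|\lesssim r$, \eqref{eq-h} allows us to linearize this symbol. We get
$$\int\big(\partial_\mu h^{a\nu}+\partial_\nu h^{a\mu}-\partial_ah^{\mu\nu}\big)\partial_\mu\xi_\nu\approx0 .$$
Integrate by parts and use $\dv\xi=0$. This gives $\int h^{a\nu}\bD\xi_\nu\approx\int\la h,\mathcal G\partial_a\xi\ra$. The field $\partial_a\xi$ is Lipschitz, so \eqref{eq-gauge} applies. Hence \eqref{eq-harm} holds for $\varphi=\xi_i\,dy_a\,dz_i$.

(iv) \emph{Tensors vanishing to second order.} Suppose that $r^j|\partial^j\varphi|\lesssim r^2$ for $j\le2$. Integrate by parts twice. The terms containing $\nabla\zeta$ are bounded and supported in $K$. The remaining term is $\approx0$ by \eqref{eq-h}.

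\smallskip
Now put $\epsilon'=\epsilon/(4M)$, and let $\varphi$ be any invariant tensor supported in $D_{1/2}$ with $\|\varphi\|_{C^{2,\epsilon'}}\le1$. By invariance, $\varphi_{ai}$ and $\partial_l\varphi_{ab}$ vanish on $\Sigma$. We choose a vector field $\xi$, vanishing on $\Sigma$, by prescribing its normal derivatives there. Note that $\sigma\mapsto\sigma-\frac12(\tr\sigma)\delta$ is invertible on symmetric tensors on $\R^4$.
\begin{itemize}
\item Choose $\partial_j\xi_i$ symmetric, so that $(\mathcal G\xi)_{ij}=\varphi_{ij}$ on $\Sigma$.
\item Choose $\partial_j\partial_l\xi_i$ by the Christoffel formula, so that $\partial_l(\mathcal G\xi)_{ij}=\partial_l\varphi_{ij}$ on $\Sigma$.
\item Choose $\partial_i\partial_l\xi_a$, so that $\partial_l(\varphi-\mathcal G\xi)_{ai}$ is skew in $i,l$ on $\Sigma$.
\end{itemize}
The first normal derivatives lie in $C^{2,\epsilon'}(\Sigma)$ and the second in $C^{1,\epsilon'}(\Sigma)$. So Whitney's extension theorem, followed by averaging, realizes them by an invariant $\xi\in C^{3,\epsilon'}$ with compact support.

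The $1$-jet of $\varphi-\mathcal G\xi$ along $\Sigma$ is that of a sum of tensors of kinds (ii) and (iii). For kind (iii), extend the coefficient off $\Sigma$ by mollifying at scale $r$. The remainder is $C^{1,1}$ with zero $1$-jet on $\Sigma$, so it is of kind (iv). This proves \eqref{eq-harm} for all such $\varphi$.

\smallskip
Let $\vartheta\in C_c^{\epsilon'}(D_{1/4})$. Apply \eqref{eq-harm} to its Newtonian potential, multiplied by a cut-off function equal to $1$ on $D_{1/3}$. The terms with derivatives of the cut-off define a bounded harmonic tensor $H_t$ on $D_{1/4}$, and
\begin{equation}\label{eq-dual}
\Big|\int\la h-H_t,\vartheta\ra\Big|\lesssim t^{k+\epsilon/2}\|\vartheta\|_{C^{\epsilon'}} .
\end{equation}
Let $B$ be a Whitney ball whose double misses $K$. Comparing $h-H_t$ with its radial mollification gives
$$\int_B|h-H_t|\lesssim\int\la h-H_t,\vartheta_B\ra+r^2\int_{2B}|\bD h|$$
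for some $\vartheta_B$ supported in $2B$ with $|\vartheta_B|+r|\partial\vartheta_B|\le1$. The sum of the $\vartheta_B$ over a Whitney cover of $\{r\ge t^M\}$ has $C^{\epsilon'}$-norm $\lesssim t^{-\epsilon/4}$. The region not covered by these balls has volume $\approx0$. So \eqref{eq-dual} and \eqref{eq-h} give
$$\int_{D_{1/8}}|h-H_t|\lesssim t^{k'} .$$

Return to the original scale. Then $\avg_{D_{t/8}(x)}|h-H_t|\lesssim t^{k'}$ for all small $t$. Since $k'$ is not an integer, summing $H_t-H_{t/2}$ over dyadic scales yields a harmonic polynomial $H$ of degree $<k'$ with $\avg_{D_t(x)}|h-H|\lesssim t^{k'}$.

By $(H_k)$, either $H=0$, or $H$ is homogeneous of an integer degree $d\in[k,k')$. In the second case, \eqref{eq-gauge} shows that $\dv H=\frac12\partial\tr H$. So $g_0^{-1}+H$ is the inverse of a background of order $d+1$. Lemma \ref{lem-formal} raises its order to $M$ by adding terms of degree at least $d+1>k'$. Together with the bound for $\int s^4$, this gives $(H_{k'})$.
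\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
It suffices to treat one $N$ at a time. Put $N'=4N+4$, choose an integer $k\ge N'(n+N'+1)$, and let $M=k+3$. By Theorem \ref{thm-rate} and Proposition \ref{prop-chart}, almost all of $S_X$ is covered by countably many sets $Z$ as in Section \ref{sct-5}. Start from $(H_\epsilon)$ and apply Propositions \ref{prop-energy} and \ref{prop-improve} finitely many times. This shows that $(H_k)$ holds at a.e.\ $x\in Z$. Fix such a point and its background $g_0$, and move $x$ to $0$.

Since $s$ is Lipschitz, $(H_k)$ gives $s\lesssim\rho^{1+k/n}\ll\rho^{N'}$ for $|y|\le C\rho$. On $D_{C\rho}\cap\{r\ge\rho^{N'}\}$, the interior estimates preceding \eqref{eq-h} give
\begin{equation}\label{eq-final}
|\partial^j(g-g_0)|\lesssim\rho^{n+k}r^{-n-j}\le\rho^{N'},\qquad j\le N'.
\end{equation}
This proves (2).

For (1), put $\sigma=\rho^{N+1}$. Let $\omega=|g-g_0|$ off $K$ and $\omega=1$ on $K$. By the segment inequality, there is a minimizing geodesic from $B_\sigma(p)$ to $B_\sigma(q)$ along which $\omega$ has integral $\lesssim\rho\,\sigma^{-n}\rho^{n+k}\le\sigma$. The map $\pi$ stretches length by a factor at most $1+C\omega$. So $d_O(\pi(p),\pi(q))\le d(p,q)+C\sigma$.

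Conversely, lift a minimizing geodesic from $\pi(p)$ to $\pi(q)$ to $\R^n$. The $\sigma^4$-neighborhood of its projection to $\R^4$ has volume $\lesssim\sigma^{12}$. So a translation in $z$ of size at most $\sigma$ moves the curve into $\{r\ge\sigma^4\}$, where \eqref{eq-final} holds. The translation changes its length by $O(\sigma)$. By Proposition \ref{prop-chart}(2), the new endpoints lie within $C\sigma$ of $p$ and $q$. Hence $d(p,q)\le d_O(\pi(p),\pi(q))+C\sigma$.

Finally, (3) follows from these distance estimates, from \eqref{eq-final}, and from $\Vol(K\cap U_{C\rho}(x))\lesssim\rho^{n+k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rect}]
Take $k$ as above. Pass to compact subsets of $Z$ on which $(H_k)$ holds uniformly, with backgrounds $g_0^x$. The inverses of $g_0^x$ and $g_0^{x'}$ are polynomials of bounded degree, and both approximate $g^{-1}$ at scale $|x-x'|$. Hence
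$$|\partial^j(g_0^x-g_0^{x'})(x)|\lesssim|x-x'|^{k-j},\qquad j<k.$$
Whitney's extension theorem and averaging over $\Gamma$ give an invariant $C^{k-1,1}$ metric $g_*$ near the subset, with the same $(k-1)$-jet as $g_0^x$ at each of its points $x$. The preceding proof applies to $g_*$, uniformly in $x$. The last assertion holds because $\Sigma$, being the fixed set of $\Gamma$, is totally geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-frame}]
Apply Theorem \ref{thm-main} with $N+2$ in place of $N$. Let $\Omega$ be the union of the sets $\pi^{-1}(O_\rho)$ over small $\rho$. The set $B_\rho(x)\setminus\Omega$ lies in $K\cup\{r\le C\rho^{N+2}\}$, which gives the volume bound.

On $\Omega$ the metric is bounded in $C^{N+2}$ in the coordinates $(y,z)$. This bounds $\Rm,\dots,\nabla^N\Rm$. By O'Neill's formulas, the curvature of the frame bundle is controlled by $\Rm$ and $\nabla\Rm$; see \cite[Section 4]{SX}.

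A loop in $\Omega$ lifts to a path in $\R^n$ whose endpoints differ by an element of $\Gamma$, and each element occurs for arbitrarily short loops near $x$. The Christoffel symbols are bounded, so parallel transport along the lift tends to the identity as the length tends to zero. Thus the limiting holonomies, written in the coordinate frame, are exactly the elements of $\Gamma$.
\end{proof}

\section{Examples}\label{sct-7}
The first example shows what the quantities of Section \ref{sct-5} measure. The second shows where the method stops.

\begin{example}
Let $X$ be the product of $\R^m$ with the Eguchi--Hanson metric
$$\frac{dr^2}{1-b^4/r^4}+r^2(\sigma_1^2+\sigma_2^2)+r^2\Big(1-\frac{b^4}{r^4}\Big)\sigma_3^2,\qquad r\ge b .$$
Then $f=(\frac12(|y|^2+r^2),y)$ is a system with $A_a=0$. On the four-dimensional factor, $B$ has the eigenvalues $\pm b^4/r^4$, each twice. Over the whole factor we therefore get $E=0$ and $V=\pi^2b^4\,dy$. This density is four times the volume missing from the cone, in agreement with \cite{BH}. In particular $W>0$ at all scales much larger than $b$. So inequality \eqref{eq-W} expresses that a uniform layer of bubbles cannot surround a point of $Z'$.
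\end{example}

\begin{example}\label{ex-ucp}
Without error terms, \eqref{eq-sys1} and \eqref{eq-sys2} read
$$4q=-\nabla V,\qquad\dv\Big(E+\tfrac12(\tr E)\,\delta-\tfrac18(\bD V)\,\delta\Big)=0 ,$$
and the matrix formed by $E$, $q$ and $V$ is positive semidefinite. For $m=1$ these conditions are satisfied by $V=y_+^4$, $q=-y_+^3$ and $E=y_+^2$. Thus the system has no unique continuation property. To pass from Theorem \ref{thm-main} to an exact orbifold structure along these lines, one needs information about the bubbles beyond Lemma \ref{lem-identity}.
\end{example}

\begin{thebibliography}{99}
\bibitem{A89} M. T. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).
\bibitem{A90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
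\bibitem{BH} O. Biquard and H.-J. Hein, \emph{The renormalized volume of a 4-dimensional Ricci-flat ALE space}, J. Differential Geom. 123 (2023).
\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.
\bibitem{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CC00} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).
\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
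\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{Co} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem{G} J. Gasqui, \emph{Sur la r\'esolubilit\'e locale des \'equations d'Einstein}, Compositio Math. 47 (1982).
\bibitem{HO} Y. Huang and T. Ozuch, \emph{Regularity of Einstein 5-manifolds via 4-dimensional gap theorems}, arXiv:2512.21317.
\bibitem{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem{LT} C. Li and G. Tian, \emph{Orbifold regularity of weak K\"ahler--Einstein metrics}, Contemp. Math. 735 (2019).
\bibitem{SX} C. Si and S. Xu, \emph{Gromov--Hausdorff limit of orthonormal frame bundles of non-collapsed manifolds with bounded Ricci curvature}, arXiv:2604.26399.
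\bibitem{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\mathbb C^n$ and Calabi--Yau metrics}, Duke Math. J. 168 (2019).
\bibitem{T90} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).
\bibitem{W} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).
\end{thebibliography}

\end{document}
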